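\documentclass[letterpaper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{corl}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Y}{\mathcal Y}
\newcommand{\Fl}{\mathcal F}
\newcommand{\PP}{\mathbf P}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\fa}{\mathfrak a}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\supp}{supp}
\def\<{\langle}
\def\>{\rangle}

\begin{document}

\title[The spectrum over infinite volume quotients]{The spectrum of the Laplacian over infinite volume quotients of $\SL_n(\R)/\SO(n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 58J50; Secondary: 22E40, 53C35}
\keywords{essential spectrum, locally symmetric spaces, Anosov subgroups}

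\begin{abstract}
We show that for $n\ge3$ the spectrum of the Laplacian over every infinite volume quotient of $\SL_n(\R)/\SO(n)$ is a half-line, and we restrict the possible values of its endpoint. The proof shows that an approximate ground state, observed from a generic point, splits off a flat factor. We also find Zariski dense Borel Anosov subgroups of $\SL_3(\R)$ for which the half-line is strictly larger than the spectrum of the symmetric space. This disproves a conjecture of Kim, Minsky and Oh.
\end{abstract}
\maketitle

\section{Introduction}

Let $G=\SL_n(\R)$, $K=\SO(n)$ and $X=G/K$, with base point $o=K$. We normalize the metric so that $d(o,e^Yo)^2=\tr Y^2$ for diagonal $Y$. Given a discrete subgroup $\Gamma\subset G$, we study the nonnegative Laplacian $\Delta$ on functions over $M=\Gamma\backslash X$. The group may have torsion; in all cases $L^2(M)$ is the space of $K$-invariant vectors in $L^2(\Gamma\backslash G)$. We write $\sigma(M)$ for the spectrum, $\lambda_0(M)$ for its minimum, and $\sigma_{\rm ess}(M)$ for what remains after removing the isolated eigenvalues of finite multiplicity. For the symmetric space itself,
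\[
\sigma(X)=[\,|\rho|^2,\infty),\qquad \rho=\Big(\frac{n-1}2,\frac{n-3}2,\dots,\frac{1-n}2\Big),\qquad |\rho|^2=\frac{n^3-n}{12}.
\]

When $n=2$, the spectrum of an infinite volume quotient is often disconnected. For instance, a convex cocompact surface whose limit set has dimension greater than $1/2$ has an isolated eigenvalue below its continuous spectrum \cite{LP}. Our main result is that gaps never occur in higher rank.

\begin{thm}\label{mainthm}
Let $n\ge3$, and let $\Gamma\subset\SL_n(\R)$ be any discrete subgroup of infinite covolume. Then
\[
\sigma(M)=\sigma_{\rm ess}(M)=[\lambda_0(M),\infty).
\]
\end{thm}

The group need not be finitely generated or Zariski dense. In Section \ref{S4} we also express $\lambda_0(M)$ in terms of a partition of $n$. As a consequence, whole intervals of values are excluded: for $n=4$ we always have $\lambda_0(M)\in\{3\}\cup[4,5]$. We do not address embedded eigenvalues or the spectral type.

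Several parts of the picture were known. Property (T) gives a uniform positive lower bound for $\lambda_0(M)$, as shown by Leuzinger \cite{Le1}. Fr\k aczyk and Gelander \cite{FG} proved that $M$ contains arbitrarily large balls of $X$, so that $\sigma(M)\supset[\,|\rho|^2,\infty)$. This determines the spectrum when $L^2(\Gamma\backslash G)$ is tempered; see Edwards and Oh \cite{EO}. The closest result to ours is due to Edwards, Fr\k aczyk, Lee and Oh \cite{EFLO}, who used \cite{FL} to prove that $\lambda_0(M)$ is not an eigenvalue when $\Gamma$ is Zariski dense. Weich and Wolf \cite{WW} excluded tempered joint eigenvalues under dynamical hypotheses on $\Gamma$. These results leave open whether the interval $[\lambda_0(M),|\rho|^2]$ can contain gaps or isolated eigenvalues. Theorem \ref{mainthm} answers this question.

That interval was expected to be a single point for the best understood groups. A finitely generated group is \emph{Borel Anosov} if the ratios of consecutive singular values of its elements grow at least exponentially in the word length. Kim, Minsky and Oh \cite{KMO} conjectured that the growth indicator function of a Zariski dense Borel Anosov subgroup in higher rank is at most $\rho$. By \cite{EO}, this is equivalent to the temperedness of $L^2(\Gamma\backslash G)$. Lutsko, Weich and Wolf \cite{LWW} proved the conjecture outside the root system $A_2$; see also \cite{Wo}. The nontempered Zariski dense groups of Fr\k aczyk and Oh \cite{FO} lie in $\SO(k,2)$ and are not Borel Anosov. We show that the conjecture fails in type $A_2$.

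\begin{thm}\label{thmAn}
There are Zariski dense Borel Anosov surface groups $\Gamma\subset\SL_3(\R)$ with $\lambda_0(\Gamma\backslash X)<|\rho|^2$. In particular, $L^2(\Gamma\backslash G)$ is not tempered.
\end{thm}

The plan of the proof of Theorem \ref{mainthm} comes from the work of Charalambous and Lu on flat manifolds \cite{CL}. They move the base point to infinity in a generic direction and find that the manifold becomes a product with a Euclidean factor, with no change in the bottom of the spectrum. Oscillations along that factor then produce the whole half-line.

In our setting there is no structure theory for $\Gamma$ from which to read off the right direction. We choose the base point at random instead, with density $f^2$, where $f$ is a positive approximate ground state, and we take the limit of $f$ rather than of the space. The limit is a random positive eigenfunction on $X$. The heart of the paper, in Section \ref{S3}, is that it splits off the flat factor of a proper parabolic subgroup. The oscillations are then supplied by the powers $f^{1+it}$.

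The splitting theorem is in the spirit of the Nevo--Zimmer theorem \cite{NZ}, which was applied to random limits in \cite{FG}. Its proof adapts the product and commutator arguments of Einsiedler and Katok \cite{EK} (see also Lindenstrauss \cite{Li}), which were applied to finite Bowen--Margulis--Sullivan measures in \cite{FL}. Our measures do not live on a homogeneous space, so we prove the versions that we need. Theorem \ref{thmAn} is independent of this analysis and is proved in Section \ref{S2}.

\section{The Split Case and an Example}\label{S2}

Let $Q=N_QA_QM_Q$ be the Langlands decomposition, relative to $o$, of a proper parabolic subgroup of $G$. Let $\rho_Q\in\fa_Q$ be half the sum of the roots of $N_Q$. We write $a^\lambda=e^{\<\lambda,\log a\>}$. A positive function $F$ on $X$ is called \emph{split along $Q$} if
\[
F(vax)=a^{\rho_Q}F(x)\qquad\text{for all } v\in N_Q,\ a\in A_Q,\ x\in X.
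\]
Since $N_QA_Q$ is normal in $Q$, translates of split functions are split. Let $p(x)$ be the heat kernel of $X$ at time $1$ with pole at $o$.

\begin{lem}\label{lemHeat}
Suppose that $F$ is split along $Q$ and $\log F$ is Lipschitz. Let $\phi$ be a bounded continuous $N_QA_Q$-invariant function on $X$. Then for $t\in\R$,
\[
\Big|\int_X p\,F^{1+it}\phi\,\Big|\le e^{-t^2|\rho_Q|^2}\int_Xp\,F\,|\phi|.
\]
\end{lem}

\begin{proof}
Horospherical coordinates identify $N_Q\backslash X$ with $\fa_Q\times X_Q$, where $X_Q$ is the symmetric space of $M_Q$. On $N_Q$-invariant functions,
\[
\Delta=\Delta_{\fa_Q}+2\partial_{\rho_Q}+\Delta_{X_Q}.
\]
Hence the image of $p(x)dx$ is the product of the heat measure of $X_Q$ and the Gaussian on $\fa_Q$ with mean $-2\rho_Q$ and covariance $2I$. In these coordinates $F(Y,y)=e^{\<\rho_Q,Y\>}F_1(y)$ and $\phi=\phi(y)$. The Gaussian integral of $e^{(1+it)\<\rho_Q,Y\>}$ is $e^{-(1+t^2)|\rho_Q|^2}$, and the inequality follows.
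\end{proof}

We now construct the groups of Theorem \ref{thmAn}. Let $\delta(\Gamma)$ be the exponential growth rate of the orbit $\Gamma o$. For a torsion-free discrete group of infinite covolume, Leuzinger \cite{Le2} (see also \cite{AZ}) proved that
\begin{equation}\label{leu}
\lambda_0(M)\le|\rho|^2-(\delta(\Gamma)-|\rho|)^2\qquad\text{if }\ \delta(\Gamma)\ge|\rho|.
\end{equation}
For $n=3$ we have $|\rho|=\sqrt2$. This is exactly the growth rate of a cocompact lattice of $\SL_2(\R)\subset\SL_3(\R)$. Such groups are Borel Anosov, as Barbot showed \cite{Ba}. We deform them in a direction which decreases area. The existence of such a direction is suggested by Hitchin's Morse theory for the energy \cite{Hi}.

\begin{proof}[Proof of Theorem \ref{thmAn}]
Let $S$ be a closed oriented surface of curvature $-1$. Let $W$ be a complex line bundle with $W^2=TS$, equipped with the induced metric and connection $D$. We regard $W$ as a real plane bundle, with complex structure $J$. In unitary frames, define a one-form with values in the symmetric endomorphisms of $W$ by
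\[
\Phi(\xi)z=\tfrac12\,\xi\bar z .
\]
On an oriented orthonormal pair $(e_1,e_2)=(1,i)$, the curvature of $D$ is $J/2$ and $\Phi\wedge\Phi=-J/2$. Since $\Phi$ is parallel, $D+\Phi$ is flat. Its holonomy $j:\pi_1S\to\SL_2(\R)$ is a lift of the uniformization.

Add a trivial line to obtain a flat connection $\nabla_0$ on $E=W\oplus\R$, with holonomy $\tau_0=j\oplus1$. Extend $\Phi$ and $J$ by zero. All representations near $\tau_0$ are faithful, discrete and Borel Anosov \cite{La,GW}.

\smallskip
\emph{The deformation.} By Riemann--Roch there is a nonzero holomorphic one-form with values in $\overline W$. Its conjugate is a $W$-valued form $u(\xi)=f\bar\xi$ with $d^Du=0$. Direct computation on $(e_1,e_2)$ gives
\begin{equation}\label{alg}
\Phi\wedge u=0,\qquad u^T\wedge u=0,\qquad u\wedge u^T=|f|^2J,\qquad \det(u(e_1),u(e_2))=-|f|^2.
\end{equation}
By the first identity, $u$ and $u^T$ are closed for the flat connections on $W$ and $W^*$. By the last, their cup squares with respect to the parallel area forms are nonzero, so both cohomology classes are nonzero. Put
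\[
b=\begin{pmatrix}0&u\\-u^T&0\end{pmatrix}.
\]

We claim that $b$ is tangent to a curve of representations. The Lie algebra of the centralizer of $\tau_0$ is spanned by $Z=\mathrm{diag}(1,1,-2)$. Hence the differential of the surface relation at $\tau_0$ has a one-dimensional cokernel, namely $H^2(\pi_1S,\mathfrak{sl}_3)$; see \cite{Go}. Near $\tau_0$, the representation variety is therefore the zero set of one smooth function $h$ on a manifold whose tangent space at $\tau_0$ is the space of cocycles. At $\tau_0$ we have $dh=0$, and the Hessian is a nonzero multiple of the cup product obstruction $c\mapsto\int_S\tr(Z\,c\wedge c)$.

This quadratic form vanishes on $b$ by \eqref{alg}. Since $[u]\ne0$, Poincar\'e duality gives a cocycle $c$ which pairs nontrivially with $b$. Apply the implicit function theorem, in local coordinates, to $(\eps,s)\mapsto\eps^{-2}h(\eps(b+sc))$. We obtain a smooth curve $\tau_\eps$ tangent to $b$. After a change of gauge, $\tau_\eps$ is the holonomy of a flat connection
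\[
\nabla_\eps=\nabla_0+\eps b+\eps^2\omega+O(\eps^3),\qquad d^{\nabla_0}\omega+b\wedge b=0.
\]

\smallskip
\emph{The growth rate.} The fixed metric on $E$ defines a $\tau_\eps$-equivariant map $\widetilde S\to X$. The induced metric is $g_\eps(\xi,\xi)=\tr\Psi_\eps(\xi)^2$, where $\Psi_\eps$ is the symmetric part of $\nabla_\eps-D$. Thus $g_0$ is half the hyperbolic metric. Because $b$ is antisymmetric,
\[
\mathrm{Area}(g_\eps)=\pi|\chi(S)|+\eps^2\int_S\<\Phi,\omega\>+O(\eps^3),
\]
where $\<\Phi,\omega\>=\sum_k\tr(\Phi(e_k)\omega(e_k))$. We have $(\nabla_0J)(\xi)=[\Phi(\xi),J]=-2\Phi(i\xi)$. Together with \eqref{alg}, this gives
\[
d\tr(J\omega)=\tr(\nabla_0J\wedge\omega)-\tr(J\,b\wedge b)=\big(-2\<\Phi,\omega\>-2|f|^2\big)\,d\mathrm{vol}.
\]
So $\int\<\Phi,\omega\>=-\int|f|^2<0$, and $\mathrm{Area}(g_\eps)<\pi|\chi(S)|$ for small $\eps\ne0$.

The volume entropy of a negatively curved metric on $S$ is at least $(2\pi|\chi(S)|/\mathrm{Area})^{1/2}$, by Katok's inequality \cite{Ka} and Manning's theorem \cite{Ma}. The equivariant map is $1$-Lipschitz for $g_\eps$. Hence $\Gamma_\eps=\tau_\eps(\pi_1S)$ satisfies $\delta(\Gamma_\eps)>\sqrt2$, and \eqref{leu} gives $\lambda_0<|\rho|^2$.

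\smallskip
\emph{Zariski density.} Suppose that $\Gamma_\eps$ is not Zariski dense along a sequence of nonzero $\eps\to0$. The Lie algebra of its Zariski closure is proper and not solvable. If it is irreducible, then $\Gamma_\eps$ lies in a conjugate of $\SO(2,1)$. This gives $\delta(\Gamma_\eps)\le1/\sqrt2$, which is impossible. Otherwise its Levi factor is the standard $\mathfrak{sl}_2$, and it has a unique invariant line or a unique invariant plane. That subspace is preserved by $\Gamma_\eps$.

Suppose that it is a line along a subsequence. The only $\tau_0$-invariant line is the third axis, so the line is spanned by $(x_\eps,1)$ with $x_\eps\to0$. For each generator $\gamma$,
\[
j(\gamma)x_\eps-x_\eps+\eps c_u(\gamma)=O(\eps^2+|\eps||x_\eps|),
\]
where $c_u$ is a cocycle representing $\pm[u]$. Since $j$ has no nonzero fixed vector, $x_\eps/\eps$ is bounded. In the limit $c_u$ is a coboundary, a contradiction. The case of a plane is dual and contradicts $[u^T]\neq0$.
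\end{proof}

\section{A Characterization of Eigenfunctions at Generic Points}\label{S3}

From now on $n\ge3$. Let $A=\exp\fa$ be the positive diagonal subgroup, $N$ and $N^-$ the upper and lower unipotent subgroups, and $\Fl$ the flag manifold, with standard flag $\xi_0$. We write $\alpha_{ij}(Y)=Y_i-Y_j$ for the roots and $U_{ij}=\{u_{ij}(s)=I+sE_{ij}\}\cong\R$ for the root groups. Define $H(g)\in\fa$ by $g\in Ke^{H(g)}N$. Elements of the Weyl group are represented in $K$.

Fix $\mu\in\fa$ with $\mu_1\ge\dots\ge\mu_n$. For $h\in G$ and $k\in K$ set
\[
e_h(go)=e^{-\<\rho+\mu,H(g^{-1}h)\>},\qquad e(x,k\xi_0)=e_k(x).
\]
We use the following theorem of Furstenberg and Karpelevich; see \cite{Fu} and \cite[Chapter XIII]{GJT}. Every positive joint eigenfunction $F$ of the invariant differential operators, with $F(o)=1$, has the form
\begin{equation}\label{poisson}
F(x)=\int_\Fl e(x,\xi)\,d\nu_F(\xi)
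\end{equation}
for a unique such $\mu$ and a unique probability measure $\nu_F$. Moreover, $\Delta F=(|\rho|^2-|\mu|^2)F$.

Let $\Y_\mu$ be the compact metrizable space of the functions \eqref{poisson}. The group $G$ acts on it by
\[
(g*F)(x)=F(g^{-1}x)/F(g^{-1}o).
\]
Throughout this section, $\PP$ is a probability measure on $\Y_\mu$ such that
\begin{equation}\label{MT}
\int\phi(g^{-1}*F)\,F(go)^2\,d\PP(F)=\int\phi\,d\PP
\end{equation}
for all $g\in G$ and all bounded Borel $\phi$. This identity expresses that the base point has been chosen with density $F^2$. Our aim is to show that $\PP$-almost every $F$ is split, unless $\mu=\rho$.

Let $V^+$, $V^-$ and $N_0$ be the groups generated by the $U_{ij}$ with, respectively,
\[
\mu_i>\mu_j,\qquad \mu_i<\mu_j,\qquad \mu_i=\mu_j\ \text{ and }\ i<j.
\]
Let $B$ be generated by $N_0$ and all diagonal matrices in $G$. It normalizes $V^\pm$.

Consider the probability measure $\Theta=\PP(dF)\,\nu_F(d\xi)\,\nu_F(d\eta)$. Uniqueness in \eqref{poisson} shows that $\nu_{g^{-1}*F}$ is the image under $g^{-1}$ of $e(go,\cdot)\nu_F/F(go)$. Hence \eqref{MT} gives
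\begin{equation}\label{conf}
\Theta(g^{-1}E)=\int_Ee(go,\xi)\,e(go,\eta)\,d\Theta
\end{equation}
for Borel sets $E\subset\Y_\mu\times\Fl\times\Fl$.

\begin{lem}\label{lemOrbit}
There is an element $w$ of the Weyl group with $w\mu=-\mu$ and $wNw^{-1}=V^-N_0$, and a $B$-invariant probability measure $m$ on $\Y_\mu$, with the following property. If $\eta_0=w\xi_0$, then the measure class of $\Theta$ is the image of the class of $dg\,m(dF)$ under
\[
(g,F)\mapsto(g*F,\,g\xi_0,\,g\eta_0).
\]
\end{lem}

\begin{proof}
The marginal $\theta$ of $\Theta$ on $\Fl\times\Fl$ also satisfies \eqref{conf}. Suppose that it charges the $G$-orbit of $z_0=(\xi_0,w\xi_0)$. On this orbit it is quasi-invariant with a smooth cocycle, so it has a smooth positive density.

For $a\in A$, the Jacobian of $a^{-1}$ along the orbit at the fixed point $z_0$ is $a^{\rho+w\rho}$. By \eqref{conf} it also equals $a^{\rho+\mu+w(\rho+\mu)}$. Hence $w\mu=-\mu$.

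The fiber of the orbit over $\xi_0$ is parametrized by $v\mapsto vz_0$, where $v\in N\cap wN^-w^{-1}$. Such a $v$ preserves Haar measure on the fiber and acts unipotently on $T_{\xi_0}\Fl$. By \eqref{conf} and $K$-invariance, the mass of the orbit is therefore a positive multiple of
\[
\int e^{-\<\rho+\mu,H(vw)\>}dv=\mathrm{const}\prod_{\alpha>0,\ w\alpha<0}\ \int_\R(1+s^2)^{-(1+\<\mu,\alpha\>)/2}ds .
\]
This is the Gindikin--Karpelevich formula \cite[Chapter IV, \S6]{He}; the integrands are positive, so it holds whether or not the integrals converge. Since the mass is finite, $w$ keeps positive every positive root orthogonal to $\mu$. Together with $w\mu=-\mu$, this gives $wNw^{-1}=V^-N_0$, which determines $w$. Thus $\theta$ is carried by a single orbit, and the stabilizer of $z_0$ is $B$.

Disintegrate $\Theta=\int m_z\,d\theta(z)$. The cocycle in \eqref{conf} does not depend on $F$, so $g_*m_z=m_{gz}$ for each $g$ and almost every $z$. Therefore $g\mapsto(g^{-1})_*m_{gz_0}$ is almost everywhere equal to a constant $m$, and $m$ is $B$-invariant.
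\end{proof}

The flags $\xi$ with $(\xi,\eta_0)\in Gz_0$ form the cell $V^-\xi_0$, and the flags $\eta$ with $(\xi_0,\eta)\in Gz_0$ form the cell $V^+\eta_0$. By the lemma, $\nu_F$ is carried by each of these cells for $m$-almost every $F$. Hence
\begin{equation}\label{cells}
F=\int_{V^-}e_v\,d\nu^-_F(v)=\int_{V^+}e_{vw}\,d\nu^+_F(v)
\end{equation}
for unique Radon measures $\nu_F^\pm$. For $a\in A$, the two measures that represent $F(a^{-1}\,\cdot)$ are
\begin{equation}\label{scale}
a^{-(\rho+\mu)}\,(\mathrm{Ad}\,a)_*\nu_F^-\qquad\text{and}\qquad a^{-w(\rho+\mu)}\,(\mathrm{Ad}\,a)_*\nu_F^+.
\end{equation}

Let $V$ be a subgroup of $V^+$ or $V^-$ which is a product of root groups. Consider a measurable family $\kappa_F$ of nonzero Radon measures on $V$, defined up to scalars for $F$ in an $A$-invariant set of full $m$-measure. We call the family \emph{adapted} if
\begin{enumerate}
\item[(a)] $\kappa_{a*F}\propto(\mathrm{Ad}\,a)_*\kappa_F$ for $a\in A$;
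\item[(b)] $\kappa_{v*F}\propto v\kappa_F$ for $v\in V$, whenever both sides are defined;
\item[(c)] the involution $(F,v)\mapsto(v^{-1}*F,v^{-1})$ preserves the measure class of $m(dF)\kappa_F(dv)$.
\end{enumerate}
Here $v\kappa$ denotes the left translate. If $(F,v)$ is sampled from this measure class, then
\begin{equation}\label{transfer}
\text{the law of }v^{-1}*F\text{ is equivalent to }m,\quad\text{and}\quad\kappa_{v^{-1}*F}\propto v^{-1}\kappa_F.
\end{equation}
So the identity behaves like a generic point of $\kappa_F$. In particular, it lies in $\supp\kappa_F$ for almost every $F$.

\begin{lem}\label{lemAd}
The families $\nu^+_F$ and $\nu^-_F$ are adapted.
\end{lem}

\begin{proof}
Properties (a) and (b) follow from uniqueness in \eqref{cells}. For (c), consider the map
\[
(g,F,v)\mapsto(g*F,\,g\xi_0,\,gv\xi_0,\,g\eta_0)
\]
on $G\times\Y_\mu\times V^-$. It is a principal bundle over its image for the action $(g,F,v)b=(gb,b^{-1}*F,b^{-1}vb)$ of $B$. The class of $dg\,m(dF)\nu^-_F(dv)$ is $B$-invariant, and it projects to the class of
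\[
\PP(dF)\,\nu_F(d\xi)\,\nu_F(d\xi')\,\nu_F(d\eta).
\]
A $B$-invariant class is determined by its projection, since its null sets are the sets which are Haar null in almost every fiber.

The involution $(g,F,v)\mapsto(gv,v^{-1}*F,v^{-1})$ commutes with $B$. As $V^-$ fixes $\eta_0$, it covers the exchange of $\xi$ and $\xi'$. It therefore preserves the class, and forgetting $g$ gives (c). For $V^+$ we exchange two samples of $\eta$ instead.
\end{proof}

\begin{lem}\label{lemProd}
Let $\kappa_F$ be adapted on $V=V'\rtimes U$, where $U$ is a root group and $V'$ is the product of the remaining root groups. Suppose that some $a\in A$ centralizes $U$ and contracts $V'$. Then, in the coordinates $v=v'u$, almost every $\kappa_F$ is a product measure. The two factors are adapted families on $V'$ and $U$.
\end{lem}

\begin{proof}
For $D\subset V$ write $D_k=a^kDa^{-k}$. We start with a covering inequality. Let $D$ be a compact neighborhood of the identity and let $D'$ be compact. Then there is a constant $C$ such that
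\begin{equation}\label{cover}
\int\frac{\varsigma(vD'_k)}{\kappa(vD_k)}\,d\kappa(v)\le C\,\varsigma(V)
\end{equation}
for all $k$ and all finite measures $\kappa,\varsigma$. To see this, choose an open neighborhood $O$ of the identity with $O^{-1}O\subset D$, and cover $(D')^{-1}$ by $C$ left translates of $O$. The integral of $1/\kappa(vD_k)$ with respect to $\kappa$ over any left translate of $O_k$ is at most $1$. Now apply Fubini's theorem.

Fix $\phi_1,\phi_2\in C_c(V')$ and $\psi_1,\psi_2\in C_c(U)$, and take $D$ to contain the supports of the functions $\phi_i\otimes\psi_j$. Let $\beta(\kappa)$ be the distance from the $2\times2$ matrix
\[
\big(\kappa(\phi_i\otimes\psi_j)/\kappa(D)\big)_{i,j}
\]
to the set of singular matrices. We claim that for every Radon measure $\kappa$,
\begin{equation}\label{blow}
\beta\big((\mathrm{Ad}\,a^{-k})_*(v^{-1}\kappa)\big)\to0\qquad(k\to\infty)
\end{equation}
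locally in $\kappa$-measure, as a function of $v$.

Let $v=v'u$ range over a compact set. The sets $vD_k$ with $k\ge0$ stay in a fixed compact set, so we may assume that $\kappa$ has compact support. Let $\tau$ be its marginal on $V'$, and let $\kappa^z$, $z\in V'$, be its conditional probabilities on $U$. Before division by $\kappa(vD_k)$, the matrix in \eqref{blow} has entries
\[
\int_{V'}\phi_i\big(a^{-k}u^{-1}(v')^{-1}zua^k\big)\ \kappa^z\big(\psi_j(u^{-1}\,\cdot)\big)\,d\tau(z).
\]
Replacing $\kappa^z$ by $\kappa^{v'}$ makes this matrix singular.

By Lusin's theorem, choose a compact set $\Omega\subset V'$ on which $z\mapsto\kappa^z$ is continuous, such that the restriction $\varsigma$ of $\kappa$ to $V\setminus\Omega U$ has small mass. The points $z$ that contribute to the integral approach $v'$ uniformly as $k\to\infty$. Also, the part of $\supp\kappa$ above them lies in $vD'_k$ for a fixed compact set $D'$. Thus for $v'\in\Omega$ the left side of \eqref{blow} is at most
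\[
\frac{\eps_k\,\kappa(vD'_k)+C'\varsigma(vD'_k)}{\kappa(vD_k)},
\]
where $\eps_k\to0$, and $C'$ and $D'$ do not depend on $\Omega$. By \eqref{cover}, the integral of this bound is at most $C(\eps_k\kappa(V)+C'\varsigma(V))$. The remaining points $v$ have measure $\varsigma(V)$, which is arbitrarily small. This proves \eqref{blow}.

By \eqref{transfer} and (a), $\beta(\kappa_{a^{-k}*F})\to0$ in $m$-measure. Since $a$ preserves $m$, we get $\beta(\kappa_F)=0$ almost everywhere. Letting the test functions run through countable dense families, we see that the bilinear form $\kappa_F(\phi\otimes\psi)$ has rank one. So $\kappa_F$ is a product.

The factors inherit (a). They inherit (b) because left translations by $v'\in V'$ and by $u\in U$ are the product maps $(z,y)\mapsto(v'z,y)$ and $(z,y)\mapsto(uzu^{-1},uy)$.

For (c), let $T$ be either $V'$ or $U$. Sample $F$ from $m$. Then sample $v,v_1$ from a product probability equivalent to $\kappa_F$, with independent $T$-coordinates and with the other coordinate in common. We have $v^{-1}v_1\in T$. By \eqref{transfer}, the law of $(v^{-1}*F,\,v^{-1}v_1)$ is in the measure class associated with the factor on $T$. Exchanging $v$ and $v_1$ preserves this law and induces the involution in (c).
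\end{proof}

The roots of $V^\pm$ span a pointed polyhedral cone. A root on an extremal ray gives a decomposition as in Lemma \ref{lemProd}, and we can repeat the argument with $V'$. Hence, for a fixed ordering of the root groups, $\nu_F^\pm$ are products of adapted families $\nu^F_{ij}$ on the groups $U_{ij}$ with $\mu_i\ne\mu_j$. Let $\Y'$ be an $A$-invariant set of full $m$-measure on which \eqref{cells} and these decompositions hold, with $0\in\supp\nu_{ij}^F$.

When $\mu_i=\mu_j$ we define $\nu^F_{ij}$ to be Lebesgue measure if $i<j$, and the Dirac mass $\delta_0$ if $i>j$. These families satisfy (a) and (c), because $m$ is $N_0$-invariant. For a given $F$ and $i\neq j$, we write
\[
i\to j\quad\text{if $\nu^F_{ij}$ is not a multiple of $\delta_0$.}
\]

\begin{lem}\label{lemComm}
For $m$-almost every $F$, if $i,j,k$ are distinct and $i\to j\to k$, then $\nu^F_{ik}$ is a multiple of Lebesgue measure.
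\end{lem}

\begin{proof}
We first show that for roots $\alpha\ne\pm\gamma$,
\begin{equation}\label{mautner}
\nu_\alpha^{u^{-1}*F}\propto\nu_\alpha^F\qquad\text{for $m(dF)\nu_\gamma^F(du)$-almost every $(F,u)$.}
\end{equation}
Choose $a\in A$ which centralizes $U_\alpha$ and contracts $U_\gamma$. Let $\phi(F)$ be a bounded Borel function of the proportionality class of $\nu^F_\alpha$. It is $a$-invariant by (a). Sample $(F,u)$ from the measure class in \eqref{mautner}, and put $F'=u^{-1}*F$. The distance between $a^l*F$ and $a^l*F'$ tends to zero as $l\to\infty$, since $\Y_\mu$ is compact. Take a compact set of almost full $m$-measure on which $\phi$ is continuous. By (c) and the invariance of $m$, both points lie in this set with probability close to $1$, uniformly in $l$. Hence $\phi(F)=\phi(F')$ almost surely, which is \eqref{mautner}.

Now consider the measure $m(dF)\,\nu_{ij}^F(ds)\,\nu_{jk}^F(dt)$ and the involutions
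\[
I_1(F,s,t)=(u_{ij}(-s)*F,-s,t),\qquad I_2(F,s,t)=(u_{jk}(-t)*F,s,-t).
\]
By (c) and \eqref{mautner}, both preserve its measure class, and both leave $\nu_{ik}^F$ unchanged up to a scalar almost everywhere. Moreover,
\[
(I_2I_1)^2(F,s,t)=(u_{ik}(-st)*F,\,s,\,t).
\]
So for almost every $(F,s,t)$, both $F$ and $F''=u_{ik}(-st)*F$ lie in $\Y'$, and $\nu^{F''}_{ik}\propto\nu^F_{ik}$.

Suppose that $\mu_i\ne\mu_k$. By (b), translation by $st$ preserves $\nu_{ik}^F$ up to a scalar. Such translations form a closed subgroup of $\R$. The distance from $0$ to $\supp\nu^F_{ij}\setminus\{0\}$ is rescaled by $A$, so by Poincar\'e recurrence it is almost surely $0$ or $\infty$. Since $i\to j\to k$, the subgroup contains arbitrarily small nonzero numbers, and hence equals $\R$. Thus $\nu^F_{ik}\propto e^{cs}ds$ for some $c=c(F)$. This number is also rescaled by $A$, so recurrence gives $c=0$.

Suppose that $\mu_i=\mu_k$. If $i<k$ there is nothing to prove. If $i>k$ and $st\ne0$, then $u_{ik}(-st)\in N^-\setminus V^-$ moves the cell $V^-\xi_0$ to a disjoint set. This is impossible, since $\nu_F$ and $\nu_{F''}$ are both carried by that cell. So this last case occurs only for a null set of $F$.
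\end{proof}

The next lemma ties the measures $\nu_{ij}^F$ to the eigenvalue.

\begin{lem}\label{lemDim}
For $m$-almost every $F$, the limits
\[
d_{ij}=\lim_{r\to0}\frac{\log\nu^F_{ij}([-r,r])}{\log r}
\]
exist and lie in $[0,1]$. With $D_{ij}=d_{ij}+d_{ji}$ we have
\begin{equation}\label{dim}
2\mu_i=\sum_{j\ne i}(D_{ij}-1)\,\sgn(\mu_i-\mu_j),\qquad 1\le i\le n.
\end{equation}
\end{lem}

\begin{proof}
For a root $\alpha$, set
\[
c_\alpha(F,t)=\log\frac{\nu^F_\alpha([-e^t,e^t])}{\nu^F_\alpha([-1,1])}.
\]
If $\alpha(\log a)=1$, then $c_\alpha(F,l+1)-c_\alpha(F,l)=c_\alpha(a^{-l}*F,1)\ge0$ for $l\in\mathbb Z$. By Birkhoff's theorem and monotonicity, $c_\alpha(F,t)/t$ has the same limit $d_\alpha\in[0,\infty]$ as $t\to+\infty$ and as $t\to-\infty$. A Radon measure on $\R$ has upper local dimension at most $1$ at almost every point. So $d_\alpha\le1$ by \eqref{transfer} when $\<\alpha,\mu\>\neq0$; the other cases are immediate.

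Let $q(F)\in(0,\infty)$ be the $\nu_F^-$-measure of the unit coordinate cube of $V^-$, divided by the $\nu_F^+$-measure of that of $V^+$. This ratio does not depend on the normalization of $F$. By Lemma \ref{lemOrbit},
\[
\rho+\mu-w(\rho+\mu)=2\mu+\sum_{\<\alpha,\mu\>>0}\alpha .
\]
Hence \eqref{scale} and the product structure give, for $Y\in\fa$,
\[
\log\frac{q(e^Y*F)}{q(F)}=-2\<\mu,Y\>+\sum_{\<\alpha,\mu\>>0}\Big(c_{-\alpha}(F,\alpha(Y))-c_\alpha(F,-\alpha(Y))-\alpha(Y)\Big).
\]
Replace $Y$ by $lY$ and divide by $l$. By recurrence, the left side tends to $0$ along a sequence $l\to\infty$. Letting $Y$ run through a basis, we obtain
\[
2\mu=\sum_{\<\alpha,\mu\>>0}(d_\alpha+d_{-\alpha}-1)\,\alpha,
\]
which is \eqref{dim}.
\end{proof}

Fix $F\in\Y'$ satisfying the last two lemmas. We say that distinct indices $i,j$ lie in the same \emph{block} if $i\to j$ and $j\to i$. By Lemma \ref{lemComm}, this defines a partition of $\{1,\dots,n\}$, and $\to$ induces a partial order on the blocks.

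\begin{lem}\label{lemBlock}
The blocks are totally ordered. If $i\to k$ and $i,k$ lie in different blocks, then $\nu^F_{ik}$ is a multiple of Lebesgue measure. On a block of size $l\ne2$, the entries of $\mu$ are $\frac{l-1}2,\frac{l-3}2,\dots,\frac{1-l}2$. On a block of size $2$, they are $\pm s/2$ with $0<s\le1$.
\end{lem}

\begin{proof}
We record four consequences of the definitions and Lemma \ref{lemComm}.
\begin{enumerate}
\item If $i\neq k$ and $\mu_i=\mu_k$, then $i,k$ lie in different blocks and $D_{ik}=1$.
\item If $i,k$ lie in different blocks, then $D_{ik}\le1$.
\item Inside a block of size at least $3$, every $D_{ij}$ equals $2$.
\item Let $I$ be a block of size at least $2$ and let $k\notin I$. Then $D_{ik}$ does not depend on $i\in I$. It equals $1$ if $k$ is comparable with $I$, and $0$ otherwise.
\end{enumerate}
For (4), suppose that $i\to k$, and let $i'$ be another element of $I$. The chains $i'\to i\to k$ and $i\to i'\to k$ show that $\nu^F_{i'k}$ and $\nu^F_{ik}$ are both Lebesgue. The case $k\to i$ is the same.

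Let $i,j$ lie in a block $I$, with $\mu_i>\mu_j$ consecutive among the values of $\mu$ on $I$. Subtracting the corresponding equations \eqref{dim} gives
\[
0<\mu_i-\mu_j=D_{ij}-1-\#\{k\notin I:\ D_{ik}=0,\ \mu_j<\mu_k<\mu_i\}.
\]
Since $D_{ij}\le2$, the set on the right is empty. Together with (1) and (4), this proves the following. If $i,k$ lie in different blocks and $D_{ik}<1$, then the values of $\mu$ on these two blocks span disjoint intervals.

Let $\bar\mu_i$ be the mean of $\mu$ over the block of $i$. For a pair as above, $\bar\mu_i-\bar\mu_k$ is nonzero and has the sign of $\mu_i-\mu_k$. Multiply \eqref{dim} by $\bar\mu_i$ and sum over $i$. We get
\[
2|\bar\mu|^2=-\sum(1-D_{ik})\,|\bar\mu_i-\bar\mu_k|\le0,
\]
where the sum is over unordered pairs in different blocks. Thus $\bar\mu=0$, and consequently $D_{ik}=1$ for all such pairs. In particular, any two blocks are comparable.

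The assertion about Lebesgue measure was proved with (4) when one of the blocks has size at least $2$. For two singletons we have $\mu_i=\mu_k=0$, and it holds by definition. Finally, only indices in the block of $i$ now contribute to \eqref{dim}, and this gives the stated entries of $\mu$.
\end{proof}

\begin{thm}\label{thmSplit}
Let $n\ge3$ and $\mu\ne\rho$, and let $\PP$ be a probability measure on $\Y_\mu$ satisfying \eqref{MT}. Then $\PP$-almost every $F$ is split along a proper parabolic subgroup. Moreover, $\mu$ has the form described in Lemma \ref{lemBlock}, for a partition with at least two blocks.
\end{thm}

\begin{proof}
The set of split functions is $G$-invariant. By Lemma \ref{lemOrbit} it suffices to treat $F$ as in Lemma \ref{lemBlock}. A single block would give $\mu=\rho$, since $n\ge3$. So the diagonal matrices and the groups $U_{ij}$ with $i\to j$ generate a proper parabolic subgroup $Q$. The roots of $N_Q$ are those which join different blocks, and $N_0\subset N_Q$.

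The measure $\nu_F^-$ is carried by $V^-\cap Q$, and its factors along the normal subgroup $V_1=V^-\cap N_Q$ are Lebesgue. In the ordered product of root elements, move those belonging to the blocks to the right. For fixed values of the block coordinates, this changes the coordinates of $V_1$ by a map which is unipotent triangular with respect to the height of roots. Its Jacobian is $1$. Hence $\nu^-_F$ is an integral of Haar measures on cosets $V_1y$ with $y\in V^-\cap Q$. By \eqref{cells}, $F$ is invariant under $V_1$. In the same way it is invariant under $V^+\cap N_Q$.

If $z\in N_0$, then $zyz^{-1}y^{-1}\in V^-\cap N_Q=V_1$. So conjugation by $z$ preserves each of these cosets and its Haar measure. Since $e_{zv}=e_{zvz^{-1}}$, the function $F$ is invariant under $N_0$ as well. These three groups generate $N_Q$.

Finally, let $a\in A_Q$, so that $\log a$ is constant on blocks and $a^\mu=1$. Let $R^+$ and $R^-$ be the sums of the positive and of the negative roots of $N_Q$. Then $(\mathrm{Ad}\,a)_*\nu_F^-=a^{-R^-}\nu_F^-$. On $\fa_Q$ we have $\rho=(R^+-R^-)/2$ and $\rho_Q=(R^++R^-)/2$. By \eqref{scale},
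\[
F(a^{-1}x)=a^{-\rho-R^-}F(x)=a^{-\rho_Q}F(x).\qedhere
\]
\end{proof}

\section{Determination of the Spectrum}\label{S4}

We now produce the measure $\PP$ from the space $M$, and transfer the oscillations of Lemma \ref{lemHeat} back to $M$. Write $\lambda_0=\lambda_0(M)$, and let $\mathcal R$ be the right regular representation on $L^2(\Gamma\backslash G)$. We regard $p$ as a bi-$K$-invariant function on $G$. Then $\mathcal R(p)$ equals $e^{-\Delta}$ on $L^2(M)$ and vanishes on its orthogonal complement.

Fix $L>2|\rho|$. Let $\Y$ be the space of positive functions $F$ on $X$ such that $F(o)=1$ and $\log F$ is $L$-Lipschitz. It is compact for locally uniform convergence, and $G$ acts on it by $*$. If a probability measure $\PP$ on $\Y$ satisfies \eqref{MT}, then for $t\in\R$ the formula
\[
(\pi_t(g)\phi)(F)=F(go)^{1+it}\,\phi(g^{-1}*F)
\]
defines a unitary representation on $L^2(\Y,\PP)$.

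\begin{prop}\label{propLimit}
For every discrete subgroup $\Gamma$ there is a probability measure $\PP$ on $\Y$ satisfying \eqref{MT}, such that
\begin{enumerate}
\item each $\pi_t$ is weakly contained in $\mathcal R$, and $\|\pi_0(p)\|=e^{-\lambda_0}$;
\item every $F\in\supp\PP$ is a joint eigenfunction, and $\Delta F=\lambda_0F$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose nonnegative compactly supported Lipschitz functions $u_j$ on $M$, of norm one, whose Rayleigh quotients tend to $\lambda_0$. By the spectral theorem, $(e^{-\Delta}-e^{-\lambda_0})u_j\to0$.

The function $k(g)=e^{-Ld(o,go)}$ is integrable, and $k\ge cp$ for some $c>0$ by the Gaussian upper bound. So the norms $\|\mathcal R(k)u_j\|$ are bounded away from zero. Put
\[
f_j=\mathcal R(k)u_j/\|\mathcal R(k)u_j\|.
\]
Then $f_j>0$ and $\log f_j$ is $L$-Lipschitz. Convolution of bi-$K$-invariant functions is commutative, so $(e^{-\Delta}-e^{-\lambda_0})f_j\to0$.

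For $x\in\Gamma\backslash G$ define $F_{j,x}\in\Y$ by $F_{j,x}(go)=f_j(xg)/f_j(x)$. Let $\PP_j$ be the image of $f_j^2\,dx$ under $x\mapsto F_{j,x}$. Since $g^{-1}*F_{j,x}=F_{j,xg}$, each $\PP_j$ satisfies \eqref{MT}. Pass to a subsequence converging weakly to a probability measure $\PP$. Testing against continuous functions shows that $\PP$ satisfies \eqref{MT}.

For $\phi\in C(\Y)$, consider the test functions
\[
\psi_j(x)=\phi(F_{j,x})\,f_j(x)^{1+it}.
\]
They satisfy
\[
\<\mathcal R(g)\psi_j,\psi_j\>=\int(\pi_t(g)\phi)\,\bar\phi\ d\PP_j\longrightarrow\<\pi_t(g)\phi,\phi\>,
\]
locally uniformly in $g$. This proves weak containment, and hence $\|\pi_0(p)\|\le e^{-\lambda_0}$. Taking $\phi=1$ and $t=0$ gives $\<\pi_0(p)1,1\>=e^{-\lambda_0}$. This proves (1), and shows that $\pi_0(p)1=e^{-\lambda_0}1$.

Let $h$ be a continuous, compactly supported, bi-$K$-invariant function. The function $\phi=\pi_0(h)1$ is continuous on $\Y$, and $\pi_0(p)\phi=e^{-\lambda_0}\phi$ by commutativity. Expanding the square and using the self-adjointness of $\pi_0(p)$, we find
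\[
\iint p(g)\,F(go)\,|\phi(g^{-1}*F)-\phi(F)|^2\,dg\,d\PP(F)=0.
\]
So $\phi(g^{-1}*F)=\phi(F)$ for all $g\in G$ and $F\in\supp\PP$. This means that
\[
\int_G h(y)F(gyo)\,dy=\phi(F)\,F(go).
\]
Thus $F$ is an eigenfunction of all these convolutions, and hence of all invariant differential operators. The identity $\pi_0(p)1=e^{-\lambda_0}1$ identifies its Laplace eigenvalue.
\end{proof}

\begin{prop}\label{propDecay}
Suppose that $n\ge3$ and $\Gamma$ has infinite covolume, and let $\PP$ be as above. Then $r(t)=\|\pi_t(p)\|$ is continuous, and there is a constant $c=c(n)>0$ such that
\[
r(t)\le e^{-\lambda_0-ct^2}.
\]
\end{prop}

\begin{proof}
Continuity follows from the bound $\|\pi_t(g)-\pi_s(g)\|\le L|t-s|\,d(o,go)$.

We have $\lambda_0>0$. Otherwise $\mathcal R$ would have almost invariant vectors, and by property (T) a nonzero invariant vector, which is impossible in infinite volume. Hence the parameter $\mu(F)$ of any $F\in\supp\PP$ satisfies
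\begin{equation}\label{eig}
|\rho|^2-|\mu(F)|^2=\lambda_0>0.
\end{equation}
Disintegrate $\PP$ over the $G$-invariant Borel function $\mu(F)$. Almost every conditional measure satisfies \eqref{MT}, since it suffices to check this on a countable dense set of pairs $(\phi,g)$ with $\phi$ continuous. By Theorem \ref{thmSplit}, $\PP$-almost every $F$ is split along some proper parabolic subgroup $Q$. There are only finitely many possible values of $|\rho_Q|^2$, all positive. Let $c$ be the least one.

The operator $\pi_t(p)$ vanishes on the orthogonal complement of the $K$-invariant functions. Let $\phi\in C(\Y)$ be $K$-invariant, and let $F$ be split along $Q$. The group $N_QA_Q$ fixes the point $F\in\Y$, so the function $go\mapsto\phi(g^{-1}*F)$ on $X$ is $N_QA_Q$-invariant. Lemma \ref{lemHeat} gives
\[
|\pi_t(p)\phi|\le e^{-ct^2}\,\pi_0(p)|\phi|\qquad\PP\text{-almost everywhere}.
\]
Taking norms finishes the proof.
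\end{proof}

We can now prove Theorem \ref{mainthm}, in the following more precise form.

\begin{thm}\label{thmFull}
Let $n\ge3$, and let $\Gamma\subset\SL_n(\R)$ be discrete and of infinite covolume. Then $\sigma(M)=\sigma_{\rm ess}(M)=[\lambda_0,\infty)$, where
\[
\lambda_0=\frac{n^3-n}{12}-\sum_{i=1}^k\frac{n_i^3-n_i}{12}-\frac12\sum_{j=1}^ls_j^2
\]
for some $k,l\ge0$, integers $3\le n_i<n$ with $n_1+\dots+n_k+2l\le n$, and real numbers $0<s_j\le1$.
\end{thm}

\begin{proof}
The operator $\pi_t(p)$ is nonnegative, by the semigroup property of the heat kernel. So $r(t)$ belongs to its spectrum. By weak containment,
\[
r(t)\in\{e^{-\lambda}:\lambda\in\sigma(M)\}\cup\{0\}.
\]
By Propositions \ref{propLimit} and \ref{propDecay}, the function $r$ is continuous, equals $e^{-\lambda_0}$ at $0$, and tends to $0$ at infinity. It therefore takes every value in $(0,e^{-\lambda_0}]$. Hence $\sigma(M)=[\lambda_0,\infty)$. This set has no isolated points, so it is also the essential spectrum.

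The formula for $\lambda_0$ follows from \eqref{eig} and Theorem \ref{thmSplit}. A block of size $n_i\ge3$ contributes $(n_i^3-n_i)/12$ to $|\mu|^2$, a block of size $2$ contributes $s_j^2/2$, and a singleton contributes nothing.
\end{proof}

We do not claim that every value allowed by Theorem \ref{thmFull} is attained. Theorem \ref{thmAn} shows that a block of size $2$ does occur for Zariski dense groups when $n=3$. In the next dimension, the theorem gives a second gap in addition to the one that comes from property (T).

\begin{corl}
For every discrete subgroup $\Gamma\subset\SL_4(\R)$,
\[
\lambda_0(\Gamma\backslash X)\in\{0\}\cup\{3\}\cup[4,5].
\]
\end{corl}

\end{document}
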